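# Resolving the moduli of stable maps in every genus, uniformly in the degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hu and Niu resolved the moduli of genus two stable maps to $\mathbb P^n$ by nine rounds of modifications. For every genus $g\ge2$ we construct a resolution by a number of rounds depending only on $g$. It is defined over $\mathbb Z[1/N_g]$, where $N_g$ is independent of the degree, the target dimension and the number of markings. The main new ingredient is a degree reduction theorem: after blowing up boundary strata, the obstruction sheaf in any degree is locally a log smooth pullback from degree at most $2g-1$.

## 1. Introduction

### The problem

Fix $g\ge 2$. Let $\overline M=\overline M_{g,m}(\mathbb P^n,d)$, with $n,d\ge1$ and universal family $(\pi,f)$. Let $M\subset\overline M$ be the locus of maps with smooth domain.

Following Hu and Niu [HN], a proper morphism $\varpi:\widetilde M\to\overline M$ is a *modular resolution* if it satisfies the conditions below. Here $\widetilde M^{\rm mc}$ is the closure of $\varpi^{-1}(M)$.

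* **(mr1)** $\widetilde M$ has smooth irreducible components and normal crossing singularities.
* **(mr2)** $\widetilde M^{\rm mc}\setminus\varpi^{-1}(M)$ is a simple normal crossing divisor in $\widetilde M^{\rm mc}$.
* **(mr3)** $\varpi$ is an isomorphism over $M$.
* **(mr4)** For all $k\ge1$, the complex $R\pi_*f^*\mathcal O(k)$ is locally diagonalizable on $\widetilde M^{\rm mc}$.

A complex is *locally diagonalizable* if it is locally represented by a matrix $\mathrm{diag}(z_1,\dots,z_r)\oplus0$ with $z_1|z_2|\cdots|z_r$. As in [HN], components carry their reduced structure, and normal crossing singularities are given by monomial equations, which need not be square-free.

Conditions (mr2) and (mr3) are phrased in [HN] in terms of a "smooth locus". We take this to be $M$, as in the proof given there. Proposition 7.1 shows that for $g\ge3$ it cannot in general mean the nonsingular locus.

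### Previous results

Resolutions are known in genus one, by Vakil–Zinger [VZ], Hu–Li [HL1] and Ranganathan–Santos-Parker–Wise [RSW]. In genus two they are due to Hu–Li–Niu [HLN] and Hu–Niu [HN, Theorem 1.3], and for the main component also to Battistella–Carocci [BC].

Hu and Niu conjecture that in genus three finitely many steps, given by their treelike structures "or their analogues", again suffice [HN, Conjecture 1.5].

In arbitrary genus, Hu–Li [HL2] and Cobos Rabano–Mann–Manolache–Picciotto [CMMP] diagonalize the complexes by blowing up Fitting ideals. The resulting spaces are in general singular.

In characteristic zero one can go further by applying Hironaka principalization to those ideals, one degree at a time. We regard this as routine. It bounds neither the number of steps nor the set of bad primes as $d$ grows. We bound both.

### Results

**Theorem A.** *For each $g\ge2$ there is an integer $N_g\geq 1$ with the following property. For all $m,n,d$ there is a proper surjective morphism $\varpi:\widetilde M\to\overline M_{g,m}(\mathbb P^n,d)$ of Deligne–Mumford type over $\mathbb Z[1/N_g]$ such that, over every algebraically closed field in which $N_g$ is invertible:*

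1. *Condition (mr1) holds.*
2. *Every $R\pi_*f^*\mathcal O(k)$, $k\ge1$, is locally diagonalizable on the whole of $\widetilde M$. In particular, the direct image of $f^*\mathcal O(k)$ formed over any reduced component is locally free.*
3. *If $d>2g-2$, then $\widetilde M^{\rm mc}$ is smooth and irreducible, and (mr2) and (mr3) hold. Thus $\varpi$ is a modular resolution.*

The bound $d>2g-2$ cannot be lowered in general, and $N_g$ cannot be chosen independently of $g$ (§7). For comparison with (2), the diagonalization for $k>1$ in [HN] is on the main component only.

The construction takes place on two families of smooth stacks of finite type over $\mathbb Z$.

* $\mathfrak P_{m,d}$ parametrizes $m$-pointed prestable curves of genus $g$ with a line bundle $L$ of degree $d$. We require that $L$ has nonnegative degree on every component, and that smooth rational components of degree zero have at least three special points.
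* $\mathfrak D_d$ is the degree $d$ part of the stack used in [HN]. It parametrizes unpointed prestable curves of genus $g$ with a reduced divisor $D$ in the smooth locus, under the same stability condition. Here $L=\mathcal O(D)$.

We write $\mathfrak B$ for any of these stacks. Its *boundary* is the normal crossing divisor of singular curves.

An *SNC pair* is a smooth stack of finite type over the base ring, with a finite list of boundary divisors whose intersections are all smooth of the expected codimension. A *monomial* is a product of local equations $u_a$ of these divisors.

A *grafted ideal* is a nowhere zero ideal that is locally of the form
$$(x_1,\dots,x_r,\mu),\qquad \mu\text{ a monomial or }0 .$$
At each point of its zero locus we require that the $dx_i$, together with the $du_a$ of the divisors through that point, are linearly independent.

A *round* is a composite of three operations on an SNC pair:

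* **(a)** take the root stack of some invertible order along every boundary divisor;
* **(b)** perform a sequence of blowups of boundary strata;
* **(c)** principalize one grafted ideal by blowing up the smooth components of its zero locus (Lemma 2.2).

Locally, a step of [HN] is a sequence of blowups of types (b) and (c) with $r\le1$.

**Theorem B.** *Fix $g\ge2$ and $K\ge1$. There are integers $\ell$ and $N$, depending only on $g$ and $K$, such that every $\mathfrak B$ admits a tower over $\mathbb Z[1/N]$*
$$\widetilde{\mathfrak B}=Y_\ell\to\cdots\to Y_0\to\mathfrak B$$
*with the following properties.*

1. *Each $Y_j$ is an SNC pair. The map $Y_0\to\mathfrak B$ is a sequence of blowups of boundary strata, and every other arrow is a round.*
2. *For $1\le k\le K$, the complex $R\pi_*L^k$ is locally diagonalizable on $\widetilde{\mathfrak B}$, with monomial entries $z_i$.*
3. *If $d>2g-2$, the tower is an isomorphism over the locus of smooth curves, and the boundary of $\widetilde{\mathfrak B}$ is the complement of that locus.*

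This proves the Hu–Niu conjecture in every genus if rounds are accepted as the "analogues" it allows. It does not prove the version with literal rooted trees.

Our construction is less explicit than those in genus at most two. The rounds come from running the algorithm of Abramovich–Temkin–Włodarczyk on one fixed variety, and we do not compute $\ell$ or $N$. The following theorem is what makes one variety enough for all degrees.

**Theorem C (degree reduction).** *Fix $K\ge1$. Over $\mathbb Z$ there is a sequence of blowups of boundary strata $Y_0\to\mathfrak B$, with $Y_0$ an SNC pair, having the following property. There is a finite smooth cover of $Y_0$ by affine schemes $U$, each with a log smooth morphism*
$$\rho:U\to\mathfrak P_{0,d'}\quad(\text{respectively }\mathfrak D_{d'}),\qquad d'\le(2g-1)K,$$
*and isomorphisms $R^1\pi_*L^k|_U\cong\rho^*R^1\pi_*L^k$ for $1\le k\le K$.*

## 2. Preliminaries

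"Locally" refers to the smooth topology. Log structures are fine and saturated (fs), and are defined by the boundary. Blowups of strata and root stacks of invertible order along the boundary are log étale.

A log smooth scheme over $\mathbb Z[1/N]$ is normal, and its *interior*, where the log structure is trivial, is dense. Its log structure consists of the functions invertible on the interior. Normalized blowups of ideals generated by such functions are log étale [Ka, Ni].

For a family of curves, $R\pi_*L$ is locally a two-term complex of free modules, compatibly with base change. Its ideals of minors are the Fitting ideals of $R^1\pi_*L$.

**Lemma 2.1.** *Given finitely many monomial ideals on finite type smooth charts of an SNC pair $Y$, there is a sequence of blowups of strata of $Y$ making all the nonzero ones invertible.*

*Proof.* After refining the charts, each ideal is pulled back from a monomial ideal of $\mathbb A^s$ along the smooth map $Y\to[\mathbb A^s/\mathbb G_m^s]$ given by the boundary. Apply the combinatorial principalization of monomial ideals [Go]. ∎

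**Lemma 2.2.** *Let $J$ be a grafted ideal on an SNC pair $Y$. Repeatedly blow up an irreducible component of $V(J)_{\rm red}$, add the exceptional divisor to the boundary, and divide $J$ by the ideal of that divisor.*

*The centres are smooth, and the process ends with an SNC pair $Y^J$. The blowup $W=\mathrm{Bl}_JY$ is normal. Locally, $Y^J\to W$ is the blowup of an ideal generated by functions that are invertible off the preimage of $\partial Y\cup V(J)$.*

*Proof.* Where $\mu=0$ there is a single smooth blowup and everything is clear.

Otherwise the local branches of $V(J)_{\rm red}$ are the $V(x_1,\dots,x_r,u_a)$ with $u_a|\mu$. Each lies in exactly one boundary divisor, and different branches lie in different divisors. So each global component has one branch at each of its points, and is smooth.

After blowing up such a branch, the new ideal is $(x_1/u_a,\dots,x_r/u_a,\mu/u_a)$ on the $u_a$-chart, and is the unit ideal on the other charts. It is again grafted. The sum of the multiplicities of its components has dropped by one, so the process ends.

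This description shows that $Y^J$ is locally the blowup of $\prod_l(x_1,\dots,x_r,\mu_l)$ for a chain of monomials $\mu_1|\mu_2|\cdots|\mu_q=\mu$.

The $\mu$-chart of $W$ is smooth, and there the $l$-th factor becomes $(\mu_l)$. The $x_i$-chart is a normal hypersurface $x_iv=\mu$. There the $l$-th factor becomes $(x_i,\mu_l)$, and $x_i$ defines the exceptional divisor. ∎

## 3. General line bundles of degree $g-1$

Consider a nodal curve over a local domain, whose nodes have equations $xy=t_e\ne0$. Call it *$H$-aligned* if, for every Laurent monomial $\prod t_e^{a_e}$ with all $|a_e|\le H$, either that monomial or its inverse is regular.

**Proposition 3.1.** *Fix a dual graph $\Gamma$ of genus $g$ and a multidegree $\underline n$ of total degree $g-1$. There is an integer $H$ with the following property.*

*Let $A$ be a complete regular local ring with algebraically closed residue field, and let $u_1,\dots,u_c$ be part of a regular system of parameters. Let $\pi:\mathcal C\to\operatorname{Spec}A$ be an $H$-aligned curve whose closed fibre $C$ has dual graph $\Gamma$ and whose $t_e$ are monomials in the $u_a$.*

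*Then there is a dense open set $\mathcal U\subset\operatorname{Pic}^{\underline n}(C)$ such that, for every line bundle $\mathcal N$ on $\mathcal C$ with $\mathcal N|_C\in\mathcal U$,*
$$R\pi_*\mathcal N\otimes A[1/(u_1\cdots u_c)]=0 .$$

The proof twists $\mathcal N$ into a semistable torsion-free sheaf. This idea comes from the theory of compactified Jacobians and Abel maps [OS, Be, AP].

*Proof.* For a half-edge $h$, write $w(h)$ for its vertex, $\bar h$ for the opposite half-edge and $t_h$ for the parameter of the node. Let $l_h>0$ be the order of $t_h$ at the maximal ideal. Let $\widetilde C_w$ be the normalized components, of genus $g_w$, and let $q_h\in\widetilde C_{w(h)}$ be the points over the nodes. Put $b_w=g_w-1-n_w$. Then $\sum b_w=-|E(\Gamma)|$.

**Step 1: choosing the twist.** Since $\Gamma$ is connected, there are integers $s_h$ with
$$s_h+s_{\bar h}=-1,\qquad \sum_{w(h)=w}s_h=b_w. \tag{1}$$
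Choose a solution minimizing the nonnegative integer
$$\sum_{\text{edges }\{h,\bar h\}} l_h\,s_h(s_h+1)/2 .$$

Assign the cost $-s_hl_h$ to the step from $w(h)$ to $w(\bar h)$. Along a simple directed cycle we may lower each $s_h$ by one and raise each $s_{\bar h}$ by one. This preserves (1) and changes the sum by the cost of the cycle. Hence cycles have nonnegative cost. Crossing an edge and returning costs $l_h>0$.

The least cost $\lambda_w$ of a walk from a fixed vertex to $w$ is therefore attained on a simple path. These costs satisfy
$$s_hl_h\le\lambda_{w(h)}-\lambda_{w(\bar h)}\le(s_h+1)l_h. \tag{2}$$

The $s_h$ are bounded independently of the lengths. Suppose $s_h>0$, and put $\Omega=\{w:\lambda_w\ge\lambda_{w(h)}\}$. By (2), $h$ leaves $\Omega$, and every half-edge $h'$ leaving $\Omega$ has $s_{h'}\ge0$. Summing (1) over $\Omega$ gives
$$s_h\le B:=\sum|b_w|+|E(\Gamma)|.$$
Thus $|s_h|\le B+1$ for all $h$.

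Take $H=3(B+1)$. Let $m_w$ be the product of the $t_h^{-s_h}$ along a cheapest simple path to $w$, and put
$$\alpha_h=m_{w(h)}\,m_{w(\bar h)}^{-1}\,t_h^{-s_h}.$$
This is a Laurent monomial in the $t_e$ with exponents at most $H$ in absolute value. It has nonnegative order by (2), so alignment gives $\alpha_h\in A$. Also $\alpha_h\alpha_{\bar h}=t_h$.

**Step 2: the twisting sheaf.** We define a fractional ideal $\mathcal F$ on the formal completion of $\mathcal C$ along $C$. Along the smooth part of the component $w$ it is $(m_w)$. At a node $xy=t_h$, where $x$ is the coordinate on the branch $h$, it is
$$\big(m_{w(h)}x^{-s_h},\ m_{w(\bar h)}y^{-s_{\bar h}}\big)=m_{w(\bar h)}\,y^{s_h}\,(\alpha_h,y).$$
This becomes $(m_{w(h)})$ on inverting $x$ and $(m_{w(\bar h)})$ on inverting $y$, so the definitions glue.

After multiplying all $m_w$ by one monomial, $\mathcal F$ is an ideal, and it contains a monomial in the $u_a$. By Grothendieck existence it comes from an ideal on $\mathcal C$. That ideal is trivial after inverting $u_1\cdots u_c$.

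The ideal $(\alpha_h,y)\subset A[x,y]/(xy-t_h)$ is $A$-free, with basis $\alpha_hx^i$ $(i\ge0)$ and $y^j$ $(j\ge1)$. Hence $\mathcal F$ is flat over $A$.

Trivialize the closed fibre of $(\alpha_h,y)$ by $\alpha_h$ on the punctured $x$-branch and by $y$ on the punctured $y$-branch. The basis becomes
$$(1,\ \bar\alpha_h/y),\qquad(\bar\alpha_{\bar h}/x,\ 1),\qquad (x^i,0),\quad(0,y^j)\quad(i,j\ge1), \tag{3}$$
where $\bar\alpha$ denotes the residue class of $\alpha$.

**Step 3: vanishing.** Let $\mathcal N$ have multidegree $\underline n$, and put
$$N_w=\mathcal N|_{\widetilde C_w}\Big(\sum_{w(h)=w}s_hq_h\Big).$$
By (1), $N_w$ has degree $g_w-1$.

By (3), a section of $(\mathcal N\otimes\mathcal F)|_C$ is a tuple of sections of the $N_w$, with at most simple poles at the $q_h$, satisfying
$$(\text{residue at }q_h)=c_h\cdot(\text{constant term at }q_{\bar h}). \tag{4}$$
At each node at most one of $c_h,c_{\bar h}$ is nonzero, since $\bar\alpha_h\bar\alpha_{\bar h}=0$.

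Choose $\mathcal N|_C$ so that $H^0(N_w)=0$ for all $w$. If all $c_h$ are set to zero, (4) has only the zero solution. The same is therefore true for general values of those $c_h$ which are nonzero. Changing the gluing of $\mathcal N|_C$ at the nodes rescales these $c_h$ arbitrarily and independently.

So $H^0((\mathcal N\otimes\mathcal F)|_C)=0$ for one choice of $\mathcal N|_C$. By semicontinuity this holds on a dense open set $\mathcal U$.

Flatness gives $\chi((\mathcal N\otimes\mathcal F)|_C)=0$. Hence $R\pi_*(\mathcal N\otimes\mathcal F)=0$ whenever $\mathcal N|_C\in\mathcal U$. Now invert $u_1\cdots u_c$. ∎

## 4. Proof of Theorem C

### Forgetting points

Let $\mathfrak B^+\to\mathfrak B$ parametrize additional smooth points $\delta_i,\delta_i'$, for $1\le i\le d$, subject to these conditions:

* they are distinct from each other and from the markings;
* $\delta_i$ and $\delta_i'$ lie on the same component;
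* $L_0=L(-\sum\delta_i)$ has degree zero on every component.

For $\mathfrak D_d$ we also require $\sum\delta_i=D$. The map $\mathfrak B^+\to\mathfrak B$ is smooth and surjective, and the curve with all its points is stable.

For $S\subset\{1,\dots,d\}$ put
$$L_S=L_0\Big(\sum_{i\in S}\delta_i\Big)\subset L .$$
Forget all points except the $\delta_i,\delta'_i$ with $i\in S$, and let $c:\mathcal C\to\mathcal C'$ be the stabilization.

The map $c$ contracts no component carrying a remaining point, and $Rc_*\mathcal O=\mathcal O$. Pullback by $c$ identifies the line bundles of multidegree zero on the two curves. So $L_S=c^*L'$ for a line bundle $L'$, and $(\mathcal C',L')$ defines a morphism
$$\rho_S:\mathfrak B^+\to\mathfrak P_{0,|S|}\quad(\text{respectively }\mathfrak D_{|S|}),\qquad \rho_S^*R^1\pi_*L^k=R^1\pi_*L_S^k .$$

This morphism factors through the smooth cover $\mathfrak P^+_{0,|S|}$ (respectively $\mathfrak D^+_{|S|}$). The first factor is an open part of a base change of $\overline M_{g,m+2d}\to\overline M_{g,2|S|}$. That map is a composite of universal curves, which are log smooth [FK]. Hence $\rho_S$ is log smooth.

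It now suffices to prove the following statement.

> After blowing up strata, there is locally a set $S$ with $|S|\le(2g-1)K$ such that $R^1\pi_*L_S^k\to R^1\pi_*L^k$ is an isomorphism for $1\le k\le K$.

First make the boundary simple. To do so, blow up the strict transforms of the loci of curves with at least $j$ nodes, in decreasing order of $j$. If $d\le(2g-1)K$ we may then take $S=\{1,\dots,d\}$. So assume $d>(2g-1)K$.

### A twist with monomial Fitting ideal

Apply Lemma 2.1 to the ideals generated by two monomials in the $t_e$ with exponents at most $H$. This gives an SNC pair $Y\to\mathfrak B$ over which the curve is everywhere $H$-aligned.

Only finitely many graphs and multidegrees occur below, and their list depends only on $g,m,d,K$. We choose $H$ so that Proposition 3.1 applies to all of them.

Fix a closed point of a finite type smooth chart of $Y\times_{\mathfrak B}\mathfrak B^+$. Let $A$ be the completion of its strictly henselian local ring, and let $C$ be the closed fibre. Every smooth point of $C$ chosen below is extended to a section over an étale neighbourhood.

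Choose a reduced divisor $G$ in the smooth locus, with $Kd+1$ points on each component of $C$.

There are smooth points $\sigma_1,\dots,\sigma_g$ of $C$ for which $H^0(\omega_C)\to\bigoplus\omega_C|_{\sigma_i}$ is an isomorphism. The transpose of this map is the differential of the Abel map $(\sigma_i)\mapsto\mathcal O(\sum\sigma_i)$. So as each $\sigma_i$ moves in its component, the Abel map is dominant onto a component of $\operatorname{Pic}(C)$.

We can therefore choose $\Sigma=\sum\sigma_i$, disjoint from the $\delta_i$, with the following property. For $k\le K$ and $G'\subset G$, every bundle
$$L^k(-\Sigma-G+G')|_C$$
of total degree $g-1$ lies in the open set given by Proposition 3.1.

Put $N_k=L^k(-\Sigma)$. We claim that $\mathrm{Fitt}_0(R^1\pi_*N_k)$ is a nonzero monomial ideal of $A$.

The bundle $N_k(-G)$ has negative degree on every component. So $R^1\pi_*N_k(-G)$ is free, of rank
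$$r=\deg G-(kd-2g+1)\le\deg G.$$
There is a presentation
$$\pi_*(N_k|_G)\to R^1\pi_*N_k(-G)\to R^1\pi_*N_k\to0 .$$

Its $r\times r$ submatrices are indexed by the subsets $G'\subset G$ of size $r$. The submatrix for $G'$ represents $R\pi_*N_k(-G+G')$. By Proposition 3.1, its determinant is invertible off the boundary. Since $A$ is factorial, this determinant is a unit times a monomial. This proves the claim.

By faithful flatness, the claim also holds on an étale neighbourhood of the point. Finitely many such neighbourhoods cover $Y$. By Lemma 2.1, further blowups of strata $Y_0\to Y$ make all the ideals $\mathrm{Fitt}_0(R^1\pi_*N_k)$ invertible.

### Selecting the points

Work near a point of one of the resulting charts of $Y_0$.

On a connected nodal curve, a section of a line bundle of multidegree zero that vanishes at a point is zero. Hence $F_k=R^1\pi_*L_0^k(-\Sigma)$ is locally free, of rank $2g-1$. We get a second presentation
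$$\bigoplus_{i=1}^d\pi_*(N_k|_{k\delta_i})\to F_k\to R^1\pi_*N_k\to0. \tag{5}$$

The maximal minors of (5) generate the same Fitting ideal, which is now invertible. So locally one of them is a nonzerodivisor dividing all the others. By Cramer's rule, its $2g-1$ columns generate the image of the first map in (5).

Let $S$ be the set of indices $i$ that occur among these columns for some $k\le K$. Then $|S|\le(2g-1)K$.

Keeping only the summands with $i\in S$ in (5) gives a presentation of $R^1\pi_*L_S^k(-\Sigma)$. Therefore
$$R^1\pi_*L_S^k(-\Sigma)\xrightarrow{\ \sim\ }R^1\pi_*L^k(-\Sigma).$$
Divide both sides by the image of $\pi_*(L_S^k|_\Sigma)=\pi_*(L^k|_\Sigma)$. This gives $R^1\pi_*L_S^k\cong R^1\pi_*L^k$. ∎

## 5. Proof of Theorem B

### Logarithmic principalization

We use the main theorem of [ATW], numbered 1.2.2 in the arXiv version.

**Theorem 5.1** (Abramovich–Temkin–Włodarczyk). *Let $X_0$ be a smooth scheme of finite type over $\mathbb Q$ with a simple normal crossing divisor, and let $I_0$ be an ideal. There is a sequence of Kummer blowups of log smooth Deligne–Mumford stacks $X_\ell\to\cdots\to X_0$, with centres over $V(I_0)$, such that $I_0\mathcal O_{X_\ell}$ is an invertible monomial ideal.*

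*For a log smooth morphism $V\to X_0$, the sequence attached to $I_0\mathcal O_V$ is the fs pullback of this sequence, with trivial blowups removed.*

We need only the following local description of Kummer blowups [ATW, ATW2]. There is an integer $e\ge1$ for which each $X_j$ is covered by finitely many log étale schemes $T$. Each $T$ is obtained from an étale chart with toric monoid $P$ by adjoining $\frac1eP$.

On $T$, the centre is an ordinary ideal
$$J_T=(x_1,\dots,x_r,\mu_1,\dots,\mu_s).$$
Here the $\mu_i$ are monomials, and $(x_i):T\to\mathbb A^r$ is log smooth for the trivial log structure on $\mathbb A^r$. The fs pullback of $X_{j+1}$ to $T$ is the normalized blowup of $J_T$, with the exceptional divisor added to the boundary.

### The fixed model

On each $\mathfrak B$, let $I$ be the product of all nonzero Fitting ideals of the sheaves $R^1\pi_*L^k$, for $1\le k\le K$.

Choose an affine smooth atlas $X_0$, of finite type over $\mathbb Z$ and with simple normal crossing boundary, of
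$$\coprod_{d'\le(2g-1)K}\big(\mathfrak P_{0,d'}\sqcup\mathfrak D_{d'}\big).$$
Let $I_0$ be the pullback of $I$, and apply Theorem 5.1 to $(X_0,I_0)$ over $\mathbb Q$.

The resulting sequence, the schemes $T$ and the ideals $J_T$ are finitely presented data. Choose $N$, divisible by $e$, so that they extend over $\Lambda=\mathbb Z[1/N]$. Enlarge $N$ so that the following remain true over $\Lambda$:

* the $X_j$ are log smooth;
* the local description above holds;
* the centres lie over $V(I_0)$;
* $I_0\mathcal O_{X_\ell}$ is invertible and monomial.

Functoriality will be used only over $\mathbb Q$. **The integers $\ell$ and $N$ depend only on $g$ and $K$.**

Now fix $\mathfrak B$ and work over $\Lambda$. Take $Y_0$ from Theorem C. Refining the cover there and taking a disjoint union, we get a smooth surjection $U\to Y_0$ from an affine scheme, and a log smooth map $\rho:U\to X_0$ with
$$I\mathcal O_U=I_0\mathcal O_U. \tag{6}$$
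Indeed, Fitting ideals commute with pullback, and the nonzero ones remain nonzero because $\rho$ is smooth on the dense interior.

We construct rounds $Y_{j+1}\to Y_j$ inductively, together with log smooth lifts of $\rho$,
$$\rho_j:U_j:=U\times_{Y_0}Y_j\to X_j .$$

### Steps (a) and (b)

Take $e$-th roots of all boundary divisors of $Y_j$. Every monomial from $U_j$ is now étale locally an $e$-th power. Choosing roots on a basis of $P^{\rm gp}$, we obtain étale local lifts of $\rho_j$ to the schemes $T$. These lifts are log smooth, since $T\to X_j$ is log étale. Finitely many of them suffice.

By Lemma 2.1, blow up strata so that each $(\mu_1,\dots,\mu_s)$ pulls back to a locally principal ideal. Call the result $Y'$, and put $U'=U\times_{Y_0}Y'$.

Étale locally on $U'$, the ideal $J_T$ pulls back to an ideal $J=(x_1,\dots,x_r,\mu)$. The map to $\mathbb A^r$ is log smooth, so the $dx_i$ are independent modulo the $du_a$. Thus $J$ is grafted. In particular, $V(J)$ is flat over $\Lambda$.

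### Descent of $J$

By flatness, two such ideals that agree over $\mathbb Q$ are equal. Over $\mathbb Q$, each local ideal $J$ is the pullback of the $j$-th Kummer centre. So these ideals glue on $U'$, and it is enough to check descent to $Y'$ over $\mathbb Q$.

Let $V$ be an affine étale cover of $(U\times_{Y_0}U)_{\mathbb Q}$, with projections $p_1,p_2$. By (6), the log smooth maps $\rho p_1$ and $\rho p_2$ pull $I_0$ back to the same ideal. By Theorem 5.1, the two pullbacks of the sequence $X_\bullet$ agree after trivial blowups are removed.

Each $p_i$ is smooth and surjective. So in both cases the removed steps are exactly those that are trivial on $U_{\mathbb Q}$. The two sequences therefore agree step by step, with their centres. Let $V^{(j)}$ be their common $j$-th term.

The maps $\rho_jp_1$ and $\rho_jp_2$ induce two $V$-morphisms $V\times_{Y_0}Y'\to V^{(j)}$. They agree over a dense open subset of $V$. Their source is normal and $V^{(j)}\to V$ has finite diagonal, so they are isomorphic.

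Hence $p_1^*J=p_2^*J$, and $J$ descends to a grafted ideal on $Y'$.

### Step (c)

Set $Y_{j+1}=(Y')^J$, as in Lemma 2.2. To construct $\rho_{j+1}$, consider
$$W=U'\times^{\rm fs}_{X_j}X_{j+1}.$$

It is log smooth over $X_{j+1}$. So it is normal, with dense interior $U'\setminus(\partial U'\cup V(J))$. It is also finite over the ordinary fibre product.

By the local description of $X_{j+1}$, it follows that $W$ is the normalization of $\mathrm{Bl}_JU'$. By Lemma 2.2, $W=\mathrm{Bl}_JU'$, and $U_{j+1}\to W$ is locally the blowup of a monomial ideal of $W$. As $U_{j+1}$ is normal, this map is log étale.

The composite $\rho_{j+1}:U_{j+1}\to W\to X_{j+1}$ is therefore log smooth. This completes the induction and proves (1).

### Diagonalization

By (6), the ideal $I\mathcal O_{Y_\ell}$ is invertible and monomial. The local rings of smooth charts of $Y_\ell$ are factorial, so each factor of $I$ is invertible and monomial as well.

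Let $\varphi\neq0$ be a matrix representing $R\pi_*L^k$ over such a local ring. Each ideal of minors $I_i(\varphi)$ is zero or generated by a monomial. Some entry $z_1$ divides all the others, so $\varphi$ is equivalent to $(z_1)\oplus\varphi'$, with
$$I_{i+1}(\varphi)=z_1I_i(\varphi').$$
Induction diagonalizes $\varphi$ with monomial entries, as in [HL2]. This proves (2).

If $d>2g-2$, then $H^1(L^k)=0$ on smooth curves. So $V(I)$, and with it every centre, lies over the boundary of $\mathfrak B$. This proves (3). ∎

## 6. Proof of Theorem A

We first show that finitely many $k$ suffice.

**Lemma 6.1.** *There is an integer $k_g$, depending only on $g$, with the following property. Let $\mathcal C$ be a prestable curve of genus $g$ over a noetherian base, and let $D$ be a relative effective Cartier divisor in its smooth locus. Then*
$$R^1\pi_*\mathcal O(k_gD)\to R^1\pi_*\mathcal O(kD)$$
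*is an isomorphism for all $k\ge k_g$.*

*Proof.* Put $E=\pi_*\omega$. By duality, $R^1\pi_*\mathcal O(kD)=E^\vee/Q(kD)$, where $Q(kD)$ is the image of the transpose of $E\to\pi_*(\omega|_{kD})$.

On $\overline M_{g,2}$ over $\mathbb Z$, with first section $\delta$, the subsheaves $Q(k\delta)$ form an ascending chain. Let $k_g\geq1$ be an index from which this chain is constant.

To prove the lemma, we may assume that the base is a complete local ring $A$ with algebraically closed residue field. Let $p$ be a closed point of $D$. Choose a section $\delta$ through $p$, and a disjoint section through the same component.

Stabilizing with these two sections preserves $E$ and a neighbourhood of $\delta$. So $Q(k\delta)$ is constant for $k\ge k_g$.

Let $x$ be a coordinate vanishing along $\delta$. Expand the evaluation map of $E$ as $\big(\sum v_ix^i\big)dx$, with $v_i\in E^\vee$. Then $Q(k\delta)$ is generated by $v_0,\dots,v_{k-1}$. Hence
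$$\sum_{i\ge0} v_ix^i=\sum_{i<k_g}v_i\phi_i,\qquad \phi_i\in A[[x]],\quad\phi_i\equiv x^i\pmod{x^{k_g}}.$$

For $k\ge k_g$, the $\phi_i$ are linearly independent in the closed fibre of the free $A$-module $\mathcal O_{kD,p}$. So they are part of a basis of that module. The contribution of $p$ to $Q(kD)$ is therefore generated by $v_0,\dots,v_{k_g-1}$, and does not depend on $k$. ∎

Apply Theorem B with $K=k_g$, and let $N_g$ be the resulting $N$. Put $\mathfrak P=\mathfrak P_{m,d}$. The map $f\mapsto f^*\mathcal O(1)$ sends $\overline M$ to $\mathfrak P$. Define
$$\widetilde M=\overline M\times_{\mathfrak P}\widetilde{\mathfrak P}.$$
The projection $\varpi$ is proper, surjective and of Deligne–Mumford type, because blowups and root stacks of invertible order have these properties.

**Proof of (1).** The stack $\overline M$ is open in the stack of $(n+1)$-tuples of sections of $L$ over $\mathfrak P$.

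Take a chart of $\widetilde{\mathfrak P}$ on which $R\pi_*L$ is diagonal, with monomial entries $z_1|\cdots|z_r$. Over this chart, $\widetilde M$ is open in the closed subscheme of a relative affine space defined by
$$z_iw_{ij}=0\qquad(1\le i\le r,\ 0\le j\le n). \tag{7}$$
The $w_{ij}$ are among the fibre coordinates.

At a point of (7), consider the least $i$, if any, with $z_i=0$. This shows that (7) is set-theoretically the union of
$$Z_0=\{w_{ij}=0\text{ for all }i\le r\}$$
and, for each boundary equation $u_a$ dividing $z_r$,
$$Z_a=\{u_a=0,\ \ w_{ij}=0\text{ for all }i\le r\text{ with }u_a\nmid z_i\}.$$

These are coordinate subspaces, smooth over $\Lambda$. On each geometric fibre they give the local branches of $\widetilde M$.

The branch $Z_a$ lies over exactly one boundary divisor, namely the one with equation $u_a$. The branch $Z_0$ lies over none. So distinct branches at a point belong to distinct global components. Hence all components are smooth, and (mr1) holds.

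**Proof of (2).** For $k\le k_g$, pull back Theorem B(2).

Locally on $\overline M$, a general hyperplane gives $f^*\mathcal O(1)\cong\mathcal O(D)$, with $D$ as in Lemma 6.1. So for $k>k_g$, the sheaves $R^1\pi_*f^*\mathcal O(k)$ and $R^1\pi_*f^*\mathcal O(k_g)$ are locally isomorphic. The same is then true on $\widetilde M$.

Over a local ring $A$, a map of finite free modules is a direct sum of three pieces: a minimal presentation of its cokernel, an identity map, and a map $A^c\to0$. Diagonalizability therefore depends only on the cokernel, and holds for all $k$.

On a reduced component, each diagonal entry is locally either zero or a nonzerodivisor. So the kernel is locally free.

**Proof of (3).** Let $d>2g-2$. By Theorem B(3), $\varpi$ is an isomorphism over $M$, and $\varpi^{-1}(M)$ is the preimage of the interior of $\widetilde{\mathfrak P}$.

Its closure is given locally by $Z_0$. Thus $\widetilde M^{\rm mc}$ is open in a vector bundle over $\widetilde{\mathfrak P}$. It is therefore smooth and irreducible. The boundary of $\widetilde{\mathfrak P}$ pulls back to a simple normal crossing divisor on it. ∎

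## 7. Sharpness and a consequence

**Proposition 7.1.** *Work over $\mathbb C$, and assume one of the following:*

* *(i) $d=2g-2$ and $1\le n\le g-3$;*
* *(ii) $d>2g-2$ and $1\le n\le g-2$.*

*Then $\overline M_g(\mathbb P^n,d)$ has a nonsingular point in the closure of $M$ at which $R\pi_*f^*\mathcal O(1)$ is not locally diagonalizable. In case (i) the point lies in $M$.*

So in case (i), conditions (mr3) and (mr4) are incompatible, and no modular resolution exists. In case (ii), a modular resolution cannot be an isomorphism over the whole nonsingular locus of the main component.

*Proof.* Take a smooth curve $C_1$ of genus $g$ and linearly independent sections $s_0,\dots,s_n\in H^0(\omega_{C_1})$ with no common zero. In case (i), use the map they define. In case (ii), attach a rational tail mapping with degree $d-2g+2$.

In both cases $H^1(L)=H^1(\omega_{C_1})$ is one-dimensional. Near this point of $\mathfrak P$, the complex $R\pi_*L$ is a row $(a_1,\dots,a_b)$ of functions vanishing at the point. The stack $\overline M$ is defined by the $n+1$ equations
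$$\sum_ia_iw_{ij}=0 .$$

Deform $L$ in a direction $\xi\in H^1(\mathcal O_{C_1})$. The derivative of the $j$-th equation is $\xi\cup s_j$. By Serre duality these derivatives are linearly independent, so the point is nonsingular.

The locus $\{a_1=\dots=a_b=0\}$ is where the curve keeps its topological type and $L$ is canonical on the genus $g$ component. It has codimension $g$ in $\mathfrak P$ in case (i), and $g+1$ in case (ii).

Its preimage in $\overline M$ has codimension $g-n-1$ or $g-n$ respectively. This is at least two, so the Fitting ideal $(a_1,\dots,a_b)$ is not principal at the point. Hence the complex is not diagonalizable there.

Off this preimage, $\overline M\to\mathfrak P$ is smooth. So the point lies in the closure of $M$. ∎

**Corollary 7.2.** *Let $\mathbb k$ be algebraically closed of characteristic $p\nmid N_g$. Every stable map of genus $g$ to a projective space over $\mathbb k$, of any degree, lifts to the Witt vectors $W(\mathbb k)$.*

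*Proof.* Constant maps lift because $\overline M_{g,m}$ is smooth over $\mathbb Z$. For $d\geq1$, lift the point along $\varpi$ to a chart (7). It lies on one of the subspaces $Z_0$ or $Z_a$. These are smooth over $\mathbb Z[1/N_g]$, so Hensel's lemma applies. ∎

By Vakil's theorem [Va], every singularity type of finite type over $\mathbb Z$ occurs on some moduli space of maps from smooth curves to projective space. In particular, for every prime $p$ some such map in characteristic $p$ does not lift. So every prime divides $N_g$ for some $g$, and the dependence of $N_g$ on the genus cannot be removed.
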